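\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\FZ}{\mathcal F^p_{\mathbb Z}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}

\title[Regularity of singular $L^p$-bundles]{Regularity of Singular Abelian $L^p$-bundles and of their monopoles in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the singularities of the $k$-forms with integer fluxes which minimize the $L^p$-energy, in every dimension and degree. For $k=2$ these are the minimizers of the abelian $p$-Yang-Mills functional. The singular set has codimension $k+1$ and its measure satisfies a universal local bound. Outside a closed subset of lower dimension it is a $C^{1,\alpha}$ submanifold, along which the form is asymptotic to the Dirac monopole of charge one. We also prove the optimal dimension bound and an Allard-type theorem for stationary forms.
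\end{abstract}
\maketitle

\section{Introduction}
Fix integers $n\geq m\geq2$, and let
$$
k:=m-1,\qquad \ell:=n-m,\qquad 1<p<m/k .
$$
For an open set $\Omega\subset\R^n$ we study the class $\FZ(\Omega)$ of $k$-forms $F\in L^p_{loc}(\Omega)$ such that, for every ball $B\subset\Omega$,
\begin{equation}\label{flux}
\int_{\de[v_0,\ldots,v_m]}F\in\mathbb Z\quad\text{for a.e. }(v_0,\ldots,v_m)\in B^{m+1},
\end{equation}
where $[v_0,\ldots,v_m]$ is the oriented simplex with the given vertices. For $k=2$ these are the normalized curvatures of singular $U(1)$-bundles, and if also $n=3$ we recover the class of Petrache and Rivi\`ere \cite{PR1} (see Remark \ref{classes}). We call $F\in\FZ(\Omega)$ a \emph{minimizer} if $\int_B|F|^p\leq\int_B|F'|^p$ whenever $B\Subset\Omega$ is a ball and $F'\in\FZ(\Omega)$ agrees with $F$ outside $B$.

The basic singular example is the following. Let $L$ be an affine $\ell$-plane with oriented normal space. The \emph{unit monopole} $\omega_L$ is the pullback of the volume form of $S^k$, normalized to have integral $1$, by the projection $\R^n\setminus L\to S^k$ onto the unit normal sphere. Thus $|\omega_L|=|S^k|^{-1}\op{dist}(\cdot,L)^{-k}$ and $d\omega_L$ is the current of integration $[L]$. Our main result says that a minimizer looks like this example near most of its singular points.

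\begin{theorem}[Main Theorem]\label{main}
There are $\alpha\in\,]0,1[$ and $C$, depending only on $n,m,p$, such that the following holds for every minimizer $F\in\FZ(\Omega)$, with $\Sigma:=\op{spt}dF$.
\begin{enumerate}
\item $F$ is locally H\"older continuous in $\Omega\setminus\Sigma$, and
$$|F(x)|\leq C\op{dist}(x,\Sigma\cup\de\Omega)^{-k}.$$
\item $\mathcal H^\ell(\Sigma\cap B_r(x))\leq Cr^\ell$ whenever $B_{2r}(x)\subset\Omega$.
\item $\Sigma$ is the disjoint union of an embedded oriented $\ell$-dimensional $C^{1,\alpha}$ submanifold $\Sigma_\reg$ and a relatively closed set $\Sigma_\sing$ of Hausdorff dimension at most $\ell-1$. The set $\Sigma_\sing$ is empty if $\ell=0$ and locally finite if $\ell=1$.
\item $dF=[\Sigma_\reg]$, with multiplicity one. Every point of $\Sigma_\reg$ has a neighborhood in which
$$
F(x)=\omega_{z+T_z\Sigma}(x)+O(|x-z|^{\alpha-k}),
$$
where $z$ is a point of $\Sigma$ nearest to $x$.
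\end{enumerate}
\end{theorem}

The unit monopole is itself a minimizer (Proposition \ref{unitmin}), so the dimension $\ell$ and the exponent $-k$ cannot be improved. In the language of vectorfields, the case $n=m=3$ reads as follows.

\begin{corollary}\label{cor3}
Let $1<p<3/2$, and let $X$ minimize the $L^p$-norm among the vectorfields on $B^3$ with integer flux through almost every sphere, with respect to compactly supported perturbations. Then $X$ is continuous outside a locally finite set $\{a_i\}$, and near $a_i$
$$
X(x)=d_i\,\frac{x-a_i}{4\pi|x-a_i|^3}+O(|x-a_i|^{\alpha-2}),\qquad d_i=\pm1 .
$$
The number of points $a_i$ in $B^3_{1/2}$ is bounded by a constant depending only on $p$.
\end{corollary}

Much of the theory does not need minimality. Write $i_aF$ for the contraction with a vector $a$, and set
$$\mathbb T(F)(a,b):=|F|^p\,a\cdot b-p|F|^{p-2}\langle i_aF,i_bF\rangle.$$
We call $F\in\FZ(\Omega)$ \emph{stationary} if
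\begin{equation}\label{stat}
\int|F|^{p-2}\langle F,dA\rangle=0\qquad\text{and}\qquad\int\sum_{a,b}\mathbb T(F)(e_a,e_b)\,\de_aY^b=0
\end{equation}
for all smooth compactly supported $(k-1)$-forms $A$ and vectorfields $Y$.

\begin{theorem}\label{mainstat}
Let $F\in\FZ(\Omega)$ be stationary. Then $F$ is locally H\"older continuous outside $\Sigma:=\op{spt}dF$. The set $\Sigma$ has Hausdorff dimension at most $\ell$, and it is locally finite if $\ell=0$. A dense relatively open subset of $\Sigma$ is an $\ell$-dimensional $C^{1,\alpha}$ submanifold. Near each point of this subset there is an integer $\kappa\geq1$ such that $dF=\kappa[\Sigma]$ and $F(x)=\kappa\,\omega_{z+T_z\Sigma}(x)+O(|x-z|^{\alpha-k})$, with $z$ as above.
\end{theorem}

\section{Motivation: the singularities of Yang-Mills minimizers}

\subsection{The comparison with harmonic maps $B^3\to S^2$}
A minimizing harmonic map from $B^3$ to $S^2$ has isolated singularities \cite{SU}, and each of them has degree $\pm1$ \cite{BCL}. In \cite{PR1} a theorem of this kind is proposed as the goal of Yang-Mills theory above the critical dimension, and two ingredients are singled out:
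\begin{enumerate}
\item[(A)] a weakly closed class of singular bundles in which to minimize;
\item[(B)] an $\e$-regularity theorem.
\end{enumerate}
That paper provides (A) for $U(1)$-bundles over $B^3$. In the same setting Petrache \cite{P1} proved (B) for minimizers, and deduced that their singular set is locally finite. The description of the singular points was left aside there. The regularity of critical points and the uniqueness of tangent forms are among the questions raised in \cite[Section 6]{P2}. For nonabelian groups in dimension $5$, existence of minimizers with isolated singularities is the subject of \cite{PR2}.

Corollary \ref{cor3} supplies the degree and the tangent form in the abelian case, and Theorem \ref{mainstat} treats stationary points. To our knowledge no regularity theorem was available for $\FZ$ when $k\geq2$ and $n>3$. The present paper makes no claim about nonabelian groups.

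\subsection{The basic difficulty: singular sets of positive dimension}
For $n>m$ the singularities are not isolated, and a bound on the energy does not bound the mass of $dF$. For minimizing harmonic maps into $S^2$, the top-dimensional part of the singular set was shown to be a H\"older continuous submanifold by Hardt and Lin \cite{HL1} in dimension $4$, and by Mi\'skiewicz \cite{Mi} in general. The case $k=1$ of our problem concerns $p$-harmonic maps into $S^1$, which were studied in the plane in \cite{HL2} and in all dimensions by Stern \cite{St}. We are not aware of a proof of parts (3) and (4) of Theorem \ref{main} for $\ell\geq1$ even in that case.

Two exponents will be used throughout:
$$
s:=m-kp\in\,]0,1[,\qquad N:=n-kp=\ell+s .
$$
The energy of $\omega_L$ in $B_r(z)$, $z\in L$, equals $\theta_0r^N$ for a constant $\theta_0>0$. A tube of radius $t$ around $L$ carries only a fraction of order $t^s$ of it. The energy is therefore not concentrated on the singular set, and this set obeys a nonlocal equation.

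\subsection{The regularity criterion}
For a stationary $F$ the quantity
$$
\theta(z,r):=r^{-N}\int_{B_r(z)}|F|^p
$$
is nondecreasing in $r$. We call $\Theta(z)$ its limit as $r\to0$. The core of the paper is the following counterpart of Allard's theorem \cite{All}.

\begin{theorem}\label{allard}
There is $\alpha\in\,]0,1[$, and for each integer $\kappa\geq1$ there are $\delta,\rho_0,C>0$, with the following property. Let $F$ be stationary in $B_2$, with $0\in\Sigma$ and
\begin{equation}\label{pinch}
\kappa^p\theta_0-\delta\leq\Theta(z)\leq\theta(z,1)\leq\kappa^p\theta_0+\delta\quad\text{for all }z\in\Sigma\cap B_1 .
\end{equation}
Then, after a rotation, $\Sigma\cap(B^m_{\rho_0}\times B^\ell_{\rho_0})$ is the graph of a map $u:B^\ell_{\rho_0}\to\R^m$ with $\|u\|_{C^{1,\alpha}}\leq C$. In this cylinder $dF=\kappa[\Sigma]$. If $x\in B_{\rho_0/2}\setminus\Sigma$ and $z\in\Sigma$ is nearest to $x$, then
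$$|F(x)-\kappa\,\omega_{z+T_z\Sigma}(x)|\leq C|x-z|^{\alpha-k}.$$
\end{theorem}

\subsection{Main points of the proof and outline of the paper}
In \textit{Section \ref{sec:disc}} we replace $F$ by the cochain of its integrals on a well-chosen triangulation, in the spirit of the deformation theorem \cite{FF}. This shows that a form with small Morrey norm is closed, as happens for the lifting of circle-valued maps of small mean oscillation \cite{BN}. It also gives a cut-off lemma, which plays the role of the Luckhaus-type lemma of \cite{P1}.

\textit{Section \ref{sec:comp}} contains $\e$-regularity and strong compactness. Compactness rests on the fact that $N$ is not an integer, an idea which goes back to \cite{Lin, NVV}. The universal energy bound is modelled on \cite{HKL}. In \textit{Section \ref{sec:tan}} we perform the dimension reduction, carried out for $k=1$ in \cite{St}, and we exclude higher charges by a convexity argument.

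\textit{Section \ref{sec:decay}} proves Theorem \ref{allard}. As in Simon's work on cylindrical tangent cones \cite{Si1}, we linearize at the monopole. We do so in a weighted supremum norm, following the scaling method of \cite{Si3}. One component of the linearized field describes the displacement of the singular set, and solves the Caffarelli-Silvestre extension problem \cite{CS} for $(-\Delta)^{1-s/2}$. The remaining component vanishes by a Liouville theorem.

Theorems \ref{main} and \ref{mainstat} are proved in \textit{Section \ref{sec:proof}}, and \textit{Section \ref{sec:unit}} shows that $\omega_L$ is a minimizer. We do not know whether the bound $\ell-1$ for $\Sigma_\sing$ is attained, and we do not study higher regularity of $\Sigma_\reg$.

Unless stated otherwise, constants depend only on $n,m,p$. Note that $p<2$.

\section{Discretization of forms with integer fluxes}\label{sec:disc}
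Let $v_0,\ldots,v_k$ be independent random points, uniformly distributed in balls of radius comparable to $h$ which lie in a ball $B$ of radius comparable to $h$. Every fixed convex combination of them has density at most $Ch^{-n}$. By Jensen's inequality,
\begin{equation}\label{mean}
\mathbb E\Big(\int_{[v_0,\ldots,v_k]}|F|\,d\mathcal H^k\Big)^p\leq Ch^{-N}\int_B|F|^p .
\end{equation}
Hence \eqref{flux} makes sense, and $\FZ$ is an additive group, closed under strong convergence. Barycentric subdivision shows that \eqref{flux} is a local condition. By mollification, a locally integrable form is closed if and only if almost all the fluxes in \eqref{flux} vanish.

We need the analogue of the closure theorem of \cite{PR1} as a tool. With the definition \eqref{flux} it has a short proof.

\begin{lemma}\label{closure}
$\FZ(\Omega)$ is sequentially closed under weak $L^p_{loc}$-convergence.
\end{lemma}
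\begin{proof}
Let $IF(v_0,\ldots,v_k):=\int_{[v_0,\ldots,v_k]}F$. It suffices to show that $I:L^p(B)\to L^p(B^{k+1})$ is compact, since then the fluxes converge a.e. along a subsequence.

Use the variables $v_0\in\R^n$ and $w_i=v_i-v_0\in B_R$. Then $I$ is bounded on $L^1$. For fixed $w$ it is a convolution in $v_0$, with multiplier bounded by a constant times the modulus of $\mu_w(\xi):=\int_{\Delta^k}e^{i\xi\cdot\sum t_iw_i}dt$. By rotation invariance and the Riemann-Lebesgue lemma, $\int_{B_R^k}|\mu_w(\xi)|^2dw\to0$ as $|\xi|\to\infty$. If $\varrho_\e$ is a mollifier, the operator $F\mapsto I(F-F*\varrho_\e)$ thus has norm tending to zero on $L^2$, and by interpolation on $L^p$. Since $F\mapsto F*\varrho_\e$ is compact on $L^p(B)$, so is $I$.
\end{proof}

In particular, given $F_0\in\FZ(\R^n)$ and a bounded open set $\Omega$, the energy in $\Omega$ attains its minimum among the forms of $\FZ(\R^n)$ equal to $F_0$ outside $\Omega$.\\

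Consider now a triangulation of $\R^n$ which is \emph{regular}, meaning that each $n$-simplex $T$, of diameter $h_T$, contains a ball of radius $h_T/C$. Let $t_v$ be the barycentric coordinate of the vertex $v$. To a real $k$-cochain $c$ one associates its Whitney form $Wc$ \cite{W}. This form is polynomial on each simplex, with matching restrictions to common faces. It satisfies $\int_\sigma Wc=c(\sigma)$ and $dWc=W\delta c$, where $\delta$ is the coboundary, and $W$ reproduces constant forms.

Let $t^*(x)$ be the $(m+1)$-th largest of the numbers $t_v(x)$, and let $S:=\{\max_vt_v=t^*\}$. This set is a locally finite union of $\ell$-dimensional polyhedra. For $x\notin S$ let $\rho(x)$ be the point whose barycentric coordinates are proportional to $(t_v-t^*)_+$. Then $\rho(x)$ lies in the $k$-skeleton, and in every simplex containing $x$. With $H(\tau,x):=(1-\tau)x+\tau\rho(x)$, define
$$
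\mathcal Rc:=Wc+\int_0^1i_{\de_\tau}H^*(W\delta c)\,d\tau .
$$

\begin{lemma}\label{recon}
For every $n$-simplex $T$,
\begin{equation}\label{Rbound}
\int_T|\mathcal Rc|^p\leq Ch_T^N\sum_{\sigma\subset T}|c(\sigma)|^p .
\end{equation}
If $\delta c$ is integer on the $m$-faces of all $T$ which meet an open set $U$, then $\mathcal Rc\in\FZ(U)$. The pullbacks of $\mathcal Rc|_U$ by diffeomorphisms, and its restrictions to almost all $m$-planes parallel to a given one, also have integer fluxes. If $\delta c$ vanishes on these faces, then $\mathcal Rc=Wc$ is closed in $U$.
\end{lemma}
\begin{proof}
Replacing the $m+1$ largest coordinates of $x\in T$ by their mean produces a point of $S\cap T$. Hence $\max_vt_v-t^*\geq\op{dist}(x,S\cap T)/(Ch_T)$, and $|D\rho|\leq Ch_T/\op{dist}(x,S\cap T)$ in $T$. It follows that
$$|\mathcal Rc|\leq C\op{dist}(x,S\cap T)^{-k}\max_{\sigma\subset T}|c(\sigma)|.$$
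This gives \eqref{Rbound}, because $kp<m$.

Fix $x\in U$ and let $U_x$ be the union of the closed simplices containing $x$, which is a contractible neighborhood of $x$. Let $Z\subset U_x$ be the boundary of an $m$-simplex, or its image under a diffeomorphism. Since $k+\ell<n$, in each of the cases of the statement almost every $Z$ misses $S$, and meets the polyhedra where $\mathcal Rc$ is not smooth in an $\mathcal H^k$-null set. Stokes' theorem on $H([0,1]\times Z)$ gives $\int_Z\mathcal Rc=\int_{\rho(Z)}Wc$. Inside the $k$-skeleton of $U_x$, the cycle $\rho(Z)$ is homologous to $\de b$ for an integral $m$-chain $b$ of $U_x$. Therefore $\int_Z\mathcal Rc=\delta c(b)\in\mathbb Z$. The last assertion is immediate.
\end{proof}

If $n=m$, the same computation shows that $d\mathcal Rc$ consists of point charges $\delta c(T)$ at the barycenters of the simplices $T$.

\begin{proposition}\label{grid}
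Let $\mathfrak h:\R^n\to\,]0,\infty[$ be $1$-Lipschitz, and let $F\in L^p_{loc}(\R^n)$ belong to $\FZ(U)$. There are a regular triangulation and balls $T^*\supset T$, with bounded overlap, such that $h_T\geq\mathfrak h(x)/C$ and $T^*\subset B_{\mathfrak h(x)}(x)$ for $x\in T$, and such that the cochain $c(\sigma):=\int_\sigma F$ has the following properties.
\begin{enumerate}
\item If $T^*\subset U$, then $\delta c$ is integer on the $m$-faces of $T$.
\item If $\sigma\subset T$ and $F_T$ is the mean of $F$ on $T^*$, then
$$
h_T^N|c(\sigma)|^p\leq C\int_{T^*}|F|^p,\qquad\int_T|\mathcal Rc-F|^p\leq C\int_{T^*}|F-F_T|^p .
$$
\end{enumerate}
In particular, $\mathcal Rc\to F$ in $L^p_{loc}$ when $\mathfrak h$ is a constant tending to zero.
\end{proposition}
\begin{proof}
Take the maximal dyadic cubes $Q$ with $\op{diam}Q\leq\inf_Q\mathfrak h/100$. Adjacent cubes have comparable sizes, so coning their faces from the centers, by induction on the dimension, gives a regular triangulation. For $T\subset Q$ let $T^*$ be the ball concentric with $Q$ of radius $2\op{diam}Q$. Move each vertex independently and uniformly in a ball whose radius is a small dimensional multiple of the local mesh size. The result is always a regular triangulation, with $T\subset T^*$, and (1) holds almost surely.

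For each $k$-face $\sigma$ of $T$ let $\Xi_{T,\sigma}:=(\int_\sigma|F-F_T|)^p$. This random variable depends on $k+1$ vertices, and each vertex enters at most $J=J(n)$ such variables. Fix the vertices one after the other. By Markov's inequality, the current vertex can be placed so that the conditional expectation of each variable depending on it is multiplied by at most $2J$, while (1) keeps conditional probability one. At the end \eqref{mean} gives, for all $T$ and $\sigma$ at once,
$$
\Xi_{T,\sigma}\leq(2J)^{k+1}\mathbb E\,\Xi_{T,\sigma}\leq Ch_T^{-N}\int_{T^*}|F-F_T|^p .
$$
Now (2) follows from \eqref{Rbound}, since $\mathcal R$ reproduces the constant form $F_T$.
\end{proof}

By approximation, $\FZ$ is invariant under diffeomorphisms, and under restriction to almost every $m$-plane parallel to a given one. Comparing a minimizer with $F+t\,dA$ and with its pullbacks by the flow of $Y$, we see that \emph{minimizers are stationary}.

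\begin{rmk}\label{classes}
Let $n=m=3$. The class of \cite{PR1}, defined by the fluxes through spheres, is the strong closure of the forms with finitely many integer charges (\cite{KR}; see also \cite{Ca}). By Proposition \ref{grid} it agrees locally with $\FZ$.

If $k=1$ and $F\in\FZ(B)$, then for almost every $x_0$ the map $u(x):=\exp(2\pi i\int_{[x_0,x]}F)$ belongs to $W^{1,p}_{loc}(B,S^1)$ and satisfies $du=2\pi iuF$. Conversely, each map in $W^{1,p}_{loc}(B,S^1)$ defines in this way an element of $\FZ(B)$, and is determined by it up to a constant phase. So our results apply to minimizing and to stationary $p$-harmonic maps into $S^1$, $1<p<2$.
\end{rmk}

\begin{lemma}\label{morrey}
There is $\e_1>0$ such that, if $F\in\FZ(U)$ and $\int_{B_r(x)}|F|^p\leq\e_1r^N$ for all balls $B_r(x)\subset U$, then $dF=0$ in $U$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{grid} with a small constant $\mathfrak h$, on a relatively compact part of $U$. If $\e_1$ is small, then $|c(\sigma)|<1/(m+1)$ for all $\sigma$ in this part. The integers $\delta c$ thus vanish, and $F$ is a limit of closed forms.
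\end{proof}

We recall from \cite{IL} that a closed $L^1$-form $G$ on a ball $B$ has a primitive $A$ with
\begin{equation}\label{poinc}
|A(x)|\leq C\int_B|G(y)|\,|x-y|^{1-n}dy .
\end{equation}

\begin{lemma}\label{cutoff}
Let $F\in\FZ(\Omega)$, $B_R\Subset\Omega$, $0<r<R$ and $\lambda:=R-r$.
\begin{enumerate}
\item There is $F'\in\FZ(\Omega)$, equal to $F$ outside $B_R$, with
$$\int_{B_R}|F'|^p\leq C\int_{B_R\setminus B_r}|F|^p+CR^n\lambda^{-kp}.$$
\item If $\int_{B_R}|F|^p\leq\lambda^N/C$, there is $F'\in\FZ(\Omega)$, equal to $F$ outside $B_R$ and to $0$ in $B_r$, with $\|F'\|_{L^p(B_R)}\leq CR\lambda^{-1}\|F\|_{L^p(B_R)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For small $h$ apply Proposition \ref{grid} in a neighborhood of $\bar B_R$, with
$$\mathfrak h(x):=\tfrac1{10}\max\big\{h,\ \min\{\lambda,\op{dist}(x,\R^n\setminus B_R)\}\big\}.$$
Call $T$ \emph{inner} if it meets $B_{r+\lambda/2}$. There are at most $C(R/\lambda)^n$ inner simplices, and they have size comparable to $\lambda$. For the other simplices $T^*$ misses $B_r$.

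For (1), on the $k$-faces of the inner simplices subtract from $c$ its integer part, rounded towards zero. The new cochain $c'$ has integer coboundary. It satisfies $|c'|\leq|c|$ everywhere and $|c'|\leq1$ on the modified faces. By \eqref{Rbound}, $\mathcal Rc'$ obeys the required bound with $B_{R+h}$ in place of $B_R$ on the right. Outside $\bar B_R$ it converges to $F$ as $h\to0$. A weak limit has integer fluxes by Lemma \ref{closure}, and we extend it by $F$.

For (2) we keep $c$. The hypothesis gives $|c|<1/(m+1)$ on the inner simplices, so $\mathcal Rc$ is closed in $B_{r+\lambda/2}$. As before we get a weak limit $F''\in\FZ(\Omega)$, equal to $F$ outside $B_R$, closed in $B_{r+\lambda/2}$, and with $\|F''\|_{L^p(B_R)}\leq C\|F\|_{L^p(B_R)}$. Let $A$ be its primitive \eqref{poinc} in $B_{r+\lambda/2}$, and let $\chi$ be a cutoff function for this ball, equal to $1$ on $B_r$. Then $F':=F''-d(\chi A)$ is as wanted.
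\end{proof}

\section{The $\e$-regularity and compactness theorems}\label{sec:comp}
Let $F$ be stationary. The trace of $\mathbb T(F)$ is $N|F|^p$. Testing \eqref{stat} with radial vectorfields gives, with $\nu:=(x-z)/|x-z|$,
\begin{equation}\label{mono}
\theta(z,R)-\theta(z,r)=p\int_{B_R(z)\setminus B_r(z)}|x-z|^{-N}|F|^{p-2}|i_\nu F|^2 .
\end{equation}
In particular $\Theta$ is upper semicontinuous.

We use the following theorem of Uhlenbeck \cite{U} and Hamburger \cite{Ham}. If $F\in L^p$ satisfies $dF=0$ and $d^*(|F|^{p-2}F)=0$ in $B_r(z)$, then for some $\gamma=\gamma(n,m,p)>0$
\begin{equation}\label{uhl}
\sup_{B_{r/2}(z)}|F|+r^\gamma[F]_{C^{0,\gamma}(B_{r/2}(z))}\leq Cr^{-k}\theta(z,r)^{1/p}.
\end{equation}

\begin{proposition}\label{epsreg}
There is $\e_0>0$ such that, if $F$ is stationary in $B_{2r}(z)$ and $\theta(z,2r)\leq\e_0$, then $dF=0$ in $B_r(z)$. Consequently $\Sigma=\{\Theta>0\}=\{\Theta\geq\e_0\}$, the form $F$ is locally H\"older continuous outside $\Sigma$, and $\mathcal H^N(\Sigma)=0$.
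\end{proposition}
\begin{proof}
For $B_t(x)\subset B_r(z)$, \eqref{mono} gives $\theta(x,t)\leq\theta(x,r)\leq2^N\e_0$, so Lemma \ref{morrey} applies. Outside $\Sigma$ we have \eqref{uhl}, whence $\Theta=0$ there. Finally, since $N<n$, the $N$-dimensional density of an integrable function vanishes $\mathcal H^N$-almost everywhere.
\end{proof}

\begin{proposition}\label{compact}
Let $F_j$ be stationary in $\Omega$ and bounded in $L^p_{loc}$. A subsequence converges strongly in $L^p_{loc}$ to a stationary form $F$, and locally uniformly outside $\Sigma(F)$. The sets $\Sigma(F_j)$ converge to $\Sigma(F)$ locally in the Hausdorff sense. If $z_j\to z$, then $\limsup\Theta_{F_j}(z_j)\leq\Theta_F(z)$. If the $F_j$ are minimizers, so is $F$.
\end{proposition}
\begin{proof}
We may assume that $F_j\rightharpoonup F$ and $|F_j|^pdx\rightharpoonup\mu\geq|F|^pdx$. The ratios $r^{-N}\mu(B_r(z))$ are nondecreasing, so they have a finite limit $\Theta_\mu(z)$ as $r\to0$. Outside the closed set $K:=\{\Theta_\mu\geq\e_0\}$, Proposition \ref{epsreg} and \eqref{uhl} give locally uniform convergence.

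Marstrand's theorem \cite[Theorem 14.10]{Mat} states that, if the $N$-dimensional density of a Radon measure exists and is positive and finite on a set of positive measure, then $N$ is an integer. Hence $\mu(K)=0$. Thus $\mu=|F|^pdx$ and the convergence is strong. It follows that $F$ is stationary and $K=\Sigma(F)$.

A point outside $K$ has a neighborhood which misses $\Sigma(F_j)$ for large $j$. Conversely, if a ball misses $\Sigma(F_j)$ for infinitely many $j$, then $dF=0$ in it. The inequality for the densities follows from \eqref{mono}.

Finally let the $F_j$ be minimizers, and let $F'\in\FZ$ equal $F$ outside a ball $B_r\Subset B_R\Subset\Omega$. Lemma \ref{cutoff}(2) gives $G_j\in\FZ$, equal to $F_j-F$ outside $B_R$ and to $0$ in $B_r$, with $G_j\to0$ in $L^p(B_R)$. Then $F'+G_j=F_j$ outside $B_R$. So $\int_{B_R}|F_j|^p\leq\int_{B_R}|F'+G_j|^p$, and we pass to the limit.
\end{proof}

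\begin{lemma}\label{universal}
If $F$ is a minimizer in $B_{2r}(z)$, then $\theta(z,r)\leq C$. In particular the set of all minimizers in $B_2$ is compact in $L^p_{loc}(B_2)$.
\end{lemma}
\begin{proof}
We may take $z=0$ and $r=1$. Let $E(t):=\int_{B_t}|F|^p$. For $1\leq t<t'\leq3/2$, minimality and Lemma \ref{cutoff}(1) give $E(t)\leq C(E(t')-E(t))+C(t'-t)^{-kp}$. Thus
$$E(t)\leq\tfrac{C}{C+1}E(t')+(t'-t)^{-kp}.$$
Iterating along $t_i=(3-\tau^i)/2$, with $\tau<1$ close to $1$, we get $E(1)\leq C$. The second claim follows from Proposition \ref{compact}.
\end{proof}

\section{Tangent forms and their charge}\label{sec:tan}
A \emph{cone} is a stationary form $F$ on $\R^n$ with $i_xF(x)=0$ almost everywhere. A \emph{tangent form} of a stationary $F$ at $z$ is a limit of the forms $r^kF(z+r\,\cdot)$ along a sequence $r\to0$. By \eqref{mono} and Proposition \ref{compact}, tangent forms exist, and they are cones with density $\Theta_F(z)$ at the origin. For a cone we set $L(F):=\{z:\ i_zF\equiv0\}$, which is a linear subspace.

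\begin{lemma}\label{cones}
Let $F\neq0$ be a cone. Then $F$ is invariant under pullback by dilations and by translations along $L(F)$. We have $\Theta\leq\Theta(0)$, with equality exactly on $L(F)$, and $\dim L(F)\leq\ell$. Moreover:
\begin{enumerate}
\item if $\dim L(F)=\ell$, then $F=\kappa\,\omega_{L(F)}$ for an integer $\kappa\geq1$ and a suitable orientation;
\item if $\dim L(F)<\ell$, then $\Sigma\neq L(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $N<n-1$, we have $\mathcal H^{n-1}(\Sigma)=0$. So almost every ray from the origin misses $\Sigma$, and so does almost every line in a given direction. Outside $\Sigma$ the form is closed, and $i_YF=0$ implies that the Lie derivative $\mathcal L_YF=d\,i_YF$ vanishes. This proves both invariances.

Next, $\Theta(z)\leq\lim_{R\to\infty}\theta(z,R)=\Theta(0)$. By \eqref{mono} equality holds if and only if $i_{x-z}F(x)=0$ a.e., that is, $z\in L(F)$. The form $F$ is the pullback of a nonzero $k$-form on the unit sphere of $L(F)^\perp$, whence $\dim L(F)\leq\ell$.

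In case (1), $F=g\,\omega_{L(F)}$ for a function $g$ on $S^k$. Test the first equation in \eqref{stat} with the pullback of a $(k-1)$-form on $S^k$, multiplied by a cutoff function which is constant on the normal spheres. This shows that $|g|^{p-2}g$ is constant. By \eqref{flux}, $g$ is an integer.

In case (2), almost every $m$-simplex misses $L(F)$. If $\Sigma=L(F)$, almost all fluxes vanish and $dF=0$. This contradicts $\Theta(0)>0$.
\end{proof}

\begin{proposition}\label{strat}
Let $F$ be stationary, and let $\Sigma^j$ be the set of points of $\Sigma$ at which all tangent forms have $\dim L\leq j$. Then $\dim_{\mathcal H}\Sigma^j\leq j$ and $\Sigma=\Sigma^\ell$. If $\ell=0$, then $\Sigma$ is locally finite. Moreover $\Theta\geq\theta_0$ on $\Sigma$.
\end{proposition}
\begin{proof}
The dimension bound is Almgren's stratification theorem \cite[Section 3.4]{Si2}. Its proof uses only the compactness of blow-ups, the upper semicontinuity of the density along them, and the fact that the density of a cone is maximal exactly on the subspace $L$. These are contained in Proposition \ref{compact} and Lemma \ref{cones}.

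If $\ell=0$ and $\Sigma$ accumulates at $z$, some tangent form at $z$ has a singular point on the unit sphere. This contradicts Lemma \ref{cones}(1).

For the last claim it suffices to show that nonzero cones have $\Theta(0)\geq\theta_0$. We use descending induction on $\dim L$. If $\dim L=\ell$, then $\Theta(0)=\kappa^p\theta_0$. Otherwise take $z\in\Sigma\setminus L$. A tangent form at $z$ is nonzero, is annihilated by $L$ and by $z$, and has density $\Theta(z)\leq\Theta(0)$.
\end{proof}

\begin{proposition}\label{split}
If $\kappa\geq2$, then $\kappa\,\omega_L$ is not a minimizer.
\end{proposition}
\begin{proof}
Suppose that it is one. Then $\omega:=\omega_L$ is stationary. Take $L=\{0\}\times\R^\ell$ with coordinates $(x,y)$, a unit vector $e\perp L$, and $Y\in C_c^\infty(B_1,\R^n)$ with $Y=e$ on $B_{1/2}$. Let $\Phi_t:=\op{id}+tY$. We displace one unit of charge by setting
$$F_t:=(\kappa-1)\,\omega+\Phi_t^*\omega\in\FZ .$$
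A change of variables shows that $\int_{B_1}|\Phi_t^*\omega|^p$ is smooth in $t$. By stationarity it equals $\int_{B_1}|\omega|^p+O(t^2)$. By strict convexity,
$$D(a,b):=\kappa^{p-1}\big((\kappa-1)|a|^p+|b|^p\big)-|(\kappa-1)a+b|^p$$
is positive unless $a=b$, in which case it vanishes. On $\{|x|<t,\ |y|<1/4\}$ we have $\Phi_t^*\omega=\omega(\cdot+te)$ for small $t>0$. By scaling, the integral of $D(\omega,\Phi_t^*\omega)$ over this set is $c_1t^s$ with $c_1>0$. Hence
$$\int_{B_1}|F_t|^p\leq\int_{B_1}|\kappa\,\omega|^p+O(t^2)-c_1t^s,$$
which contradicts minimality because $s<2$.
\end{proof}

\section{The decay theorem near a flat monopole}\label{sec:decay}
In this section $\kappa\geq1$ is fixed, and all constants except $\alpha$ may depend on it. Let $\mathcal M$ be the set of forms $\kappa\,\omega_L$ with $0\in L$. It is a Grassmannian of oriented $m$-planes, and we give it a rotation invariant distance. For $M\in\mathcal M$ we denote by $L_M$ its axis and by $\Pi_M$ the projection onto $L_M^\perp$, and we set $M^z:=M(\cdot-z)$. For $z\in\Sigma$ define
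\begin{gather*}
U(z,r):=\{X\in B_r(z):\ \op{dist}(X,\Sigma)\geq r/10\},\\
e(z,r):=\min_{M\in\mathcal M}\ r^k\sup_{U(z,r)}|F-M^z| .
\end{gather*}
Let $M_{z,r}$ attain the minimum.

We call a stationary form on $B_4$ \emph{$\eta$-flat} if for all $z\in\Sigma\cap B_2$ and $r\leq1$ there is $M\in\mathcal M$ such that
\begin{itemize}
\item $|F-M^z|\leq\eta r^{-k}$ on $U(z,r)$;
\item each of the sets $\Sigma$ and $z+L_M$, intersected with $B_{2r}(z)$, lies within distance $\eta r$ of the other one.
\end{itemize}

\begin{lemma}\label{flat}
For every $\eta>0$ there is $\delta>0$ such that \eqref{pinch} implies that $\delta^kF(\delta\,\cdot)$ is $\eta$-flat.
\end{lemma}
\begin{proof}
Otherwise there are $F_j$, $\delta_j\to0$, $z_j\in\Sigma(F_j)\cap B_{2\delta_j}$ and $r_j\leq\delta_j$ at which the condition fails. Along a subsequence, $r_j^kF_j(z_j+r_j\,\cdot)$ converges to a stationary form on $\R^n$, singular at the origin. Its singular points are limits of singular points, so at each of them $\theta(z,r)=\kappa^p\theta_0$ for all $r$. The limit is thus a cone with $\Sigma=L$. By Lemma \ref{cones} it belongs to $\mathcal M$, and Proposition \ref{compact} gives a contradiction.
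\end{proof}

We record two consequences of $\eta$-flatness for small $\eta$. First, $|M^z(X)|^{-2/k}$ is a fixed multiple of the quadratic polynomial $|\Pi_M(X-z)|^2$. Therefore the values of a monopole on a ball away from its axis determine the axis and the orientation, in a Lipschitz way. It follows that $M_{z,r}$ satisfies the two flatness conditions with $C\eta$ in place of $\eta$.

Now let $z,z'\in\Sigma\cap B_2$, $|z-z'|\leq r/4$ and $r/2\leq r'\leq r\leq1$. Let $v$ be a unit normal to the axis of $M_{z,r}$. The ball $B_{r/20}(z'+rv/4)$ lies in $U(z,r)\cap U(z',r')$. Comparing the two monopoles on it, we get
\begin{equation}\label{coh}
\op{dist}(M_{z,r},M_{z',r'})+r^{-1}|\Pi_{M_{z,r}}(z'-z)|\leq C\big(e(z,r)+e(z',r')\big).
\end{equation}

Second, if $\eta\leq b<1$, then $\Sigma\cap B_r(z)$ can be covered by $C_nb^{-\ell}$ balls of radius $br$ centered on $\Sigma$. Fix $b\leq1/2$ with $C_nb^{s/2}\leq1$ and iterate. For $z\in\Sigma\cap B_1$ and $t\leq r\leq1/4$ this gives
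\begin{equation}\label{tube}
|\{X\in B_r(z):\ \op{dist}(X,\Sigma)<t\}|\leq Cr^{\ell+s/2}\,t^{m-s/2}.
\end{equation}

\subsection{A Liouville theorem}
Write $X=(x,y)\in\R^m\times\R^\ell$, $r:=|x|$, $\xi:=x/r\in S^k$ and $L:=\{x=0\}$. Let $M:=\kappa\,\omega_L$. The derivative at $M$ of the map $F\mapsto|F|^{p-2}F$ is a constant multiple of
$$
\mathbb AG:=r^\beta\big(G+(p-2)G^0\big),\qquad\beta:=k(2-p),
$$
where $G^0$ is the orthogonal projection of $G$ onto the line spanned by $M$. The quantity $\langle\mathbb AG,G\rangle$ is comparable to $r^\beta|G|^2$. Set
$$
\Lambda(X):=(1+|X|)^\alpha+\log_+(1/r).
$$

\begin{lemma}\label{liouville}
There is $\alpha=\alpha(n,m,p)\in\,]0,1[$ with the following property. Let $G$ be a smooth $k$-form on $\R^n\setminus L$ with $dG=0$ and $d^*(\mathbb AG)=0$. Assume that $G$ has zero flux through the spheres linking $L$, and that $|G|\leq K\Lambda r^{-k}$ for some $K$. Then $G=0$.
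\end{lemma}
\begin{proof}
The form $G$ is locally integrable on $\R^n$, and its flux through almost every simplex boundary vanishes. So it is closed on $\R^n$. Let
$$Q:=\langle\mathbb AG,G\rangle,\qquad f(R):=R^{-N}\int_{B_R}Q.$$
Since $\beta-2k=-kp$, we have $Q\leq CK^2\Lambda^2r^{-kp}$. Hence $f(R)=O(R^{2\alpha})$ as $R\to\infty$.

Let $A$ be the primitive \eqref{poinc} of $G$ in $B_{2R}$. It is bounded by $CR$ times the maximal function of $|G|\chi_{B_{2R}}$. As $0<\beta<m$, the weight $r^\beta$ is of class $A_2$, and Muckenhoupt's theorem \cite[Chapter V]{Stein} yields
\begin{equation}\label{wpoinc}
\int_{B_{2R}}r^\beta|A|^2\leq CR^2\int_{B_{2R}}Q ,
\end{equation}
with $C$ independent of $R$, $K$ and $\alpha$. Also, \eqref{poinc} gives $|A|=O(r^{1-k}\log^2r)$ near $L$.

The equation $\int\langle\mathbb AG,dA'\rangle=0$ holds for every compactly supported $A'$ such that $|A'|+r|dA'|$ is locally bounded off $L$ and is $O(r^{1-k}\log^2r)$ near $L$. Indeed, cutting off $A'$ at $r\sim\rho$ produces an error $O(\rho^s|\log\rho|^3)$. We use this in two ways. Below $\varphi=\varphi(|X|)$ is smooth, constant near $0$ and supported in $B_{2R}$, and $\nu:=X/|X|$. Note that $i_\nu\mathbb AG=r^\beta i_\nu G$, because $i_\nu M=0$.

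First let $\Phi_t(X):=(1+t\varphi)X$. Taking $A'=\Phi_t^*A-A$, we see that the energy $\int_{B_{2R}}\langle\mathbb A\Phi_t^*G,\Phi_t^*G\rangle$ is least at $t=0$. We have
$$\Phi_t^*G=(1+t\varphi)^kG\circ\Phi_t+t(1+t\varphi)^{k-1}d\varphi\wedge i_X(G\circ\Phi_t),$$
and $\mathbb A$ is homogeneous of degree $\beta$. Changing variables, differentiating at $t=0$ and using $n+\beta-2k=N$, we obtain
$$\int(N\varphi+|X|\varphi')\,Q=2\int|X|\varphi'\,r^\beta|i_\nu G|^2.$$
Letting $\varphi$ approximate characteristic functions of balls, we get
\begin{equation}\label{linmono}
f(2R)-f(R)=2\int_{B_{2R}\setminus B_R}|X|^{-N}r^\beta|i_\nu G|^2 .
\end{equation}

Next take $A'=\varphi A$, where $\varphi\geq0$, $\varphi=1$ on $B_R$ and $|\varphi'|\leq2/R$. Then $\int\varphi\,Q=-\int\varphi'r^\beta\langle i_\nu G,A\rangle$. The Cauchy-Schwarz inequality, \eqref{wpoinc} and \eqref{linmono} give
$$f(R)^2\leq C\,f(2R)\,\big(f(2R)-f(R)\big).$$
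Hence $f(2R)\geq4^{\alpha_0}f(R)$ for all $R$, where $\alpha_0>0$ depends only on $n,m,p$. If $\alpha<\min\{\alpha_0,1\}$, the growth bound forces $f\equiv0$.
\end{proof}

\subsection{The decay estimate}
From now on $\alpha$ is given by Lemma \ref{liouville}.

\begin{proposition}\label{decay}
There is $\eta_0>0$ such that every $\eta_0$-flat stationary form satisfies $e(z,r)\leq(r/D(z))^\alpha$ for $z\in\Sigma\cap B_1$ and $r\leq D(z):=(1-|z|)/10$.
\end{proposition}
\begin{proof}
For $0<\tau<1$ let $\mathcal S_\tau$ be the supremum of $\max\{r/D(z),\tau\}^{-\alpha}e(z,r)$ over these pairs $(z,r)$. It is finite, and we must show that $\mathcal S_\tau\leq1$ for all $\tau$. Suppose instead that there are $\eta_j$-flat forms $F_j$, with $\eta_j\to0$, and numbers $\tau_j$ for which $\mathcal S_{\tau_j}>1$.\\

\textbf{Step 1.} \textit{The blow-up.} Choose $(z_j,r_j)$ realizing at least half of the supremum, and let $\e_j:=e(z_j,r_j)\in\,]0,\eta_j]$. Then $r_j/D(z_j)\to0$. We translate, dilate and rotate, so that $z_j=0$, $r_j=1$ and $M_{0,1}=M$. We keep the notations $F_j$ and $\Sigma_j$. By the choice of $(z_j,r_j)$, for every $R$ and all large $j$,
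$$
e(z,t)\leq4\e_j\max\{1,t\}^\alpha\qquad\text{for }z\in\Sigma_j\cap B_R,\ t\leq R .
$$
We sum \eqref{coh} over dyadic scales, going from $(0,1)$ up to a scale comparable to $1+|z|+t$, and then down to $(z,t)$. For $z\in\Sigma_j$ and $t$ in any bounded range, and for large $j$, we get
\begin{equation}\label{tilt}
\begin{split}
\op{dist}(M_{z,t},M)&\leq C\e_j\big((1+|z|+t)^\alpha+\log_+(1/t)\big),\\
|\Pi_Mz|&\leq C\e_j(1+|z|)^{1+\alpha},
\end{split}
\end{equation}
with $C$ independent of the range. Together with flatness, this shows that $\Sigma_j\to L$ locally in the Hausdorff sense.

Given $y\in\R^\ell$, take $z_j^y\in\Sigma_j$ nearest to $(0,y)$. If $X=(x,y)$ stays in a compact set disjoint from $L$, then $X\in U(z_j^y,2r)$ for large $j$. Hence by \eqref{tilt}
\begin{equation}\label{near}
|F_j(X)-M(X-z_j^y)|\leq C\e_j\Lambda(X)r^{-k}.
\end{equation}
So the forms $G_j:=(F_j-M)/\e_j$ are locally bounded outside $L$.

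There they are closed and solve $d^*(\mathbb A_jG_j)=0$, where $\mathbb A_j$ is the mean of the derivative of $F\mapsto|F|^{p-2}F$ on the segment from $M$ to $F_j$. These coefficients are locally uniformly positive definite, and they are locally bounded in $C^{0,\gamma}$ by \eqref{uhl}. By the interior Schauder estimates, a subsequence of $G_j$ converges locally uniformly outside $L$ to a smooth form $G$ with
$$dG=0,\qquad d^*(\mathbb AG)=0.$$
The flux of $F_j$ through the boundary of a fixed simplex linking $L$ is an integer for large $j$, and it converges to the flux of $M$. So $G$ has zero flux around $L$. Finally, let $u(y)$ be a limit point of $\Pi_Mz_j^y/\e_j$. Then $u(0)=0$, and by \eqref{tilt} and \eqref{near}
\begin{equation}\label{Gbound}
|G(x,y)+\de_{u(y)}M(x)|\leq C\Lambda r^{-k},\qquad|u(y)|\leq C(1+|y|)^{1+\alpha}.
\end{equation}

\textbf{Step 2.} \textit{The balance of forces.} Let $\varphi=\varphi(r,y)$ be smooth, with bounded support and with $\de_r\varphi=0$ near $r=0$. Let $e_a$, $1\leq a\leq m$, be a coordinate vector of $\R^m$. In this step the constants may depend on $\varphi$. By \eqref{stat},
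$$\int\mathbb T(F_j)(e_a,\nabla\varphi)=0.$$
Since $i_{\nabla\varphi}M=0$, we have $\mathbb T(M)(e_a,\nabla\varphi)=|M|^p\xi_a\de_r\varphi$. This function has zero integral on every sphere $\{r=\text{const},\,y=\text{const}\}$.

Let $\rho$ be small. In $\{r<\rho\}$ the vector $\nabla\varphi$ is parallel to $L$. Take a point $X\notin\Sigma_j$ of this region in the support of $\varphi$. Let $z\in\Sigma_j$ be nearest to $X$, and $t:=|X-z|$. For large $j$ we have $t\leq2\rho$. Now $X\in U(z,2t)$, and by flatness $X$ is at distance at least $t/2$ from the axis of $M^z_{z,2t}$. This monopole is annihilated by the vectors parallel to its axis. Thus \eqref{tilt} gives $|F_j(X)|\leq Ct^{-k}$ and $|i_{\nabla\varphi}F_j(X)|\leq C\e_j|\log t|\,t^{-k}$. Therefore
$$|\mathbb T(F_j)(e_a,\nabla\varphi)|\leq p|F_j|^{p-1}|i_{\nabla\varphi}F_j|\leq C\e_j|\log t|\,t^{-kp}.$$
We sum over dyadic values of $t$, using \eqref{tube} and $m-kp=s$. The integral of the left side over $\{r<\rho\}$ is then at most $C\e_j\rho^{s/4}$. Dividing by $\e_j$ and linearizing $\mathbb T$ in $\{r>\rho\}$, we conclude that
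\begin{equation}\label{force}
\lim_{\rho\to0}\int_{\{r>\rho\}}r^\beta\Big(\langle M,G\rangle\,\xi_a\de_r\varphi-\langle i_{e_a}M,i_{\nabla\varphi}G\rangle\Big)=0 .
\end{equation}

\textbf{Step 3.} \textit{The displacement of the axis.} In Steps 3 and 4 we multiply $M$ and $G$ by the same constant, so that $M$ is the pullback of the standard volume form $\op{vol}$ of $S^k$. We view $\R^n\setminus L$ as $\mathbb H\times S^k$, where $\mathbb H:=\{(r,y):r>0\}$. On $S^k$ let $\zeta_a:=i_{\nabla\xi_a}\op{vol}$. With $c_0:=|S^k|/m$ we have
$$
d\zeta_a=-k\,\xi_a\op{vol},\qquad\int_{S^k}\xi_a\xi_b=c_0\delta_{ab},\qquad\int_{S^k}\langle\zeta_a,\zeta_b\rangle=kc_0\delta_{ab},
$$
and $i_{e_a}M=r^{-1}\zeta_a$. The span of the forms $\zeta_a$ and $\xi_a\op{vol}$ is invariant under the operators $d$ and $d^*$ of the sphere.

Let $\mathcal P$ be the $L^2(S^k)$-orthogonal projection onto this span, acting on the second factor of $\mathbb H\times S^k$. Then $\mathcal P$ commutes with $d$ and preserves the bidegree. It is symmetric for the form $\int\langle\mathbb A\,\cdot,\cdot\rangle$, because $\mathbb A$ acts on each bidegree as multiplication by a function of $r$. It is also bounded in the supremum norm on each sphere, uniformly in $r$ and $y$.

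We can write $\mathcal PG=\sum_a(\gamma_a\wedge\zeta_a-kw_a\xi_aM)$, with functions $w_a$ and $1$-forms $\gamma_a$ on $\mathbb H$. Since $\mathcal PG$ is closed, $\gamma_a=dw_a$. Thus
$$
\mathcal PG=\sum_ad(w_a\zeta_a)=\mathcal L_VM,\qquad V:=r\sum_aw_ae_a .
$$
For a constant vector $u$, the form $\de_uM=\sum_ad(r^{-1}u_a\zeta_a)$ is fixed by $\mathcal P$. Applying $\mathcal P$ to \eqref{Gbound} on each sphere, we find $|w+u(y)/r|\leq C\Lambda$ and $|dw-u(y)r^{-2}dr|\leq C\Lambda/r$. Hence
\begin{equation}\label{Vbound}
|V+u(y)|\leq Cr\Lambda,\qquad|V|\leq C(1+|X|)^{1+\alpha},\qquad|\nabla V|\leq C\Lambda .
\end{equation}

Only $\mathcal PG$ contributes to the integral of the integrand of \eqref{force} over a sphere. This integral equals
$$
-kc_0\,r^{\beta-k}\big(w_a\de_r\varphi+r\nabla w_a\cdot\nabla\varphi\big)=-kc_0\,r^{s-1}\nabla V_a\cdot\nabla\varphi .
$$
So \eqref{force} becomes
\begin{equation}\label{CS}
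\int_{\mathbb H}r^{s-1}\nabla V_a\cdot\nabla\varphi\,dr\,dy=0 .
\end{equation}
Replacing $\varphi(r,y)$ by $\varphi(\max\{r,\rho\},y)$ and letting $\rho\to0$, we extend \eqref{CS} to all locally Lipschitz $\varphi$ on $\mathbb H$ with bounded support and $|\nabla\varphi|\leq C\Lambda$.

We claim that $V$ is an affine function of $y$ alone. It suffices to prove this after mollifying $V$ in $y$. Then all $y$-derivatives of $V$ solve \eqref{CS}, and their products with cutoff functions are admissible test functions. Iterating Caccioppoli's inequality and using \eqref{Vbound}, we get
$$\int_{\mathbb H\cap B_R}r^{s-1}|\nabla_y^iV|^2\leq C_iR^{N+2+2\alpha-2i}\qquad(R\geq1).$$
For large $i$ the right side tends to zero as $R\to\infty$. So $V$ is a polynomial in $y$, of degree at most one by \eqref{Vbound}. Testing \eqref{CS} with $\varphi_1(r)\varphi_2(y)$, where $\varphi_1'\in C_c^\infty(]0,\infty[)$ is arbitrary, now gives $\de_rV=0$. This proves the claim. As $u(0)=0$, we have $V=By$ for a linear map $B:\R^\ell\to\R^m$.\\

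\textbf{Step 4.} \textit{Conclusion.} The form $G-\mathcal PG$ is closed and solves $d^*(\mathbb A\,\cdot)=0$ outside $L$. It has zero flux, since $\mathcal PG$ is exact. By \eqref{Gbound} it is bounded by $C\Lambda r^{-k}$. Lemma \ref{liouville} shows that it vanishes, so $G=\mathcal L_{By}M$.

Let $J(x,y):=(By,-B^{T}x)$, a skew-symmetric map, and let $M_t:=(\exp tJ)^*M$. Since $M$ is closed and is annihilated by the vectors of $L$, the derivative of $M_t$ at $t=0$ is $G$. Returning to the original normalization, we have $M_{\e_j}\in\mathcal M$ and
$$F_j-M_{\e_j}=o(\e_j)\quad\text{uniformly on }\{|X|\leq1,\ r\geq1/20\}.$$
This set contains $U(0,1)$ for large $j$, which contradicts $e(0,1)=\e_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allard}]
By Lemma \ref{flat} we may rescale and assume that $F$ is $\eta_0$-flat. Then $e(z,r)\leq Cr^\alpha$ for $z\in\Sigma\cap B_{1/2}$ and $r\leq1/20$. By \eqref{coh}, $M_{z,r}$ has a limit $M_z$ as $r\to0$, and $\op{dist}(M_{z,r},M_z)\leq Cr^\alpha$. Applying \eqref{coh} with $r=4|z-z'|$, we get for nearby points of $\Sigma$
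\begin{equation}\label{whit}
\op{dist}(M_z,M_{z'})\leq C|z-z'|^\alpha,\qquad|\Pi_{M_z}(z'-z)|\leq C|z-z'|^{1+\alpha}.
\end{equation}

Choose coordinates in which $M_0$ has axis $\{x=0\}$, and take $\rho_0$ small. By \eqref{whit}, in the cylinder $B^m_{\rho_0}\times B^\ell_{\rho_0}$ the set $\Sigma$ is the graph of a map $u$ with small Lipschitz constant, defined on a subset of $B^\ell_{\rho_0}$. The spheres $\{|x|=\rho_0\}\times\{y\}$ lie in $U(0,2\rho_0)$. So the flux of $F$ through them is $\kappa+O(\rho_0^\alpha)$, and it equals $\kappa$ because it is an integer. Every disc $B^m_{\rho_0}\times\{y\}$ therefore meets $\Sigma$, and $u$ is defined on all of $B^\ell_{\rho_0}$. Now \eqref{whit} says that $u$ is $C^{1,\alpha}$, with tangent planes $L_{M_z}$.

Let $\Psi(x,y):=(x-u(y),y)$. The integrable form $F-\Psi^*M_0$ is closed outside $\Sigma$ and has zero flux around it. Hence it is closed in the cylinder, and $dF=\kappa[\Sigma]$. Finally, if $z\in\Sigma$ is nearest to $X$, then $X\in U(z,2|X-z|)$. The bounds on $e(z,r)$ and on $\op{dist}(M_{z,r},M_z)$ give the asymptotic estimate.
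\end{proof}

\section{Proof of Theorems \ref{main} and \ref{mainstat}}\label{sec:proof}
We will use the following consequence of \eqref{mono}: if $|z-z_0|\leq r\leq r_1/2$, then
\begin{equation}\label{shift}
\theta(z,r)\leq(1-r/r_1)^{-N}\theta(z_0,r_1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainstat}]
The first two assertions are contained in Propositions \ref{epsreg} and \ref{strat}. The function $\Theta|_\Sigma$ is upper semicontinuous, so by Baire's theorem its continuity points are dense in $\Sigma$. Let $z_0$ be one of them. By Proposition \ref{compact}, a tangent form at $z_0$ has density at least $\Theta(z_0)$ at all its singular points. By Lemma \ref{cones} it is a monopole, and $\Theta(z_0)=\kappa^p\theta_0$ for an integer $\kappa\geq1$. Continuity and \eqref{shift} show that \eqref{pinch} holds after rescaling a small ball around $z_0$. We conclude by Theorem \ref{allard}.
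\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Part (1)} follows from \eqref{uhl} and Lemma \ref{universal}.\\

\textbf{Part (3).} Let $\delta$ be the constant of Theorem \ref{allard} for $\kappa=1$, and set
$$\Sigma_\sing:=\{\Theta\geq\theta_0+\delta/2\},\qquad\Sigma_\reg:=\Sigma\setminus\Sigma_\sing.$$
The first set is relatively closed. Since $\Theta\geq\theta_0$ on $\Sigma$, \eqref{shift} shows that Theorem \ref{allard} applies with $\kappa=1$ near each point of $\Sigma_\reg$. This gives the regularity of $\Sigma_\reg$ and the local statements in (4).

Tangent forms of $F$ are minimizers. If one of them has $\dim L=\ell$, it is a unit monopole by Lemma \ref{cones} and Proposition \ref{split}, and the density at that point is $\theta_0$. Hence $\Sigma_\sing$ is empty if $\ell=0$, and otherwise it lies in $\Sigma^{\ell-1}$. The dimension bound follows from Proposition \ref{strat}.

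If $\ell=1$ and $\Sigma_\sing$ accumulates at $z$, some tangent form at $z$ has a point of density at least $\theta_0+\delta/2$ on the unit sphere. It then has a whole ray of such points, which contradicts the dimension bound.\\

\textbf{Part (2).} We use a covering argument related to \cite{CN}. Let $\mathcal C$ be the compact set of minimizers in $B_2$. Let $\#(F,t)$ be the least number of balls of radius $t$ covering $\Sigma(F)\cap\bar B_1$, and define
$$b(t):=\sup\{t'^{\,\ell}\,\#(F,t'):\ F\in\mathcal C,\ t\leq t'\leq1\}.$$
This is a finite nonincreasing function, and by scaling it suffices to bound it.

Fix $F_*\in\mathcal C$. By (3), we can cover $\Sigma_\sing(F_*)\cap\bar B_1$ by finitely many open balls $B_{r_i}(x_i)$, with $x_i\in\bar B_1$, $r_i\leq1/2$ and $\sum_ir_i^\ell\leq1/2$. No balls are needed if $\ell=0$. Let $z$ be a point of $\bar B_1$ outside these balls.
\begin{itemize}
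\item If $z\notin\Sigma(F_*)$, a fixed neighborhood of $z$ misses $\Sigma(F)$ for all $F\in\mathcal C$ close to $F_*$.
\item If $z\in\Sigma_\reg(F_*)$, then \eqref{shift} shows that these $F$ satisfy \eqref{pinch}, at a fixed scale, around each of their singular points near $z$. In a fixed neighborhood of $z$, the set $\Sigma(F)$ is thus contained in a graph with uniform bounds.
\end{itemize}
We cover the remaining part of $\bar B_1$ by finitely many such neighborhoods, and we rescale each ball $B_{2r_i}(x_i)$ to $B_2$. For $F$ close to $F_*$ and small $t$ we obtain
$$t^\ell\,\#(F,t)\leq C(F_*)+\sum_ir_i^\ell\,b(t/r_i)\leq C(F_*)+\tfrac12b(t).$$
Finitely many of these neighborhoods of forms $F_*$ cover $\mathcal C$. Hence $b(t)\leq C+b(t)/2$ for all $t\leq1$, as wanted.\\

\textbf{Part (4).} It remains to prove the identity $dF=[\Sigma_\reg]$ across $\Sigma_\sing$. By (2), $[\Sigma_\reg]$ is locally a rectifiable current, while $dF$ is the boundary of a locally integrable one. Their difference is thus locally a flat $\ell$-chain, supported in the closed $\mathcal H^\ell$-null set $\Sigma_\sing$. Such a chain vanishes \cite[4.1.20]{Fe}.
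\end{proof}

Corollary \ref{cor3} is the case $n=m=3$, by Remark \ref{classes}.

\section{The case of the unit monopole}\label{sec:unit}
We finally show that the singularities described in Theorem \ref{main} do occur. The proof adapts the ball construction of Jerrard \cite{J} and Sandier \cite{Sa}. Together with Proposition \ref{split}, it shows that $\kappa\,\omega_L$, $\kappa\geq1$, is a minimizer exactly when $\kappa=1$.

\begin{proposition}\label{unitmin}
The unit monopole $\omega=\omega_L$ is a minimizer in $\R^n$.
\end{proposition}
\begin{proof}
Restricting a competitor to the $m$-planes orthogonal to $L$ does not increase its pointwise norm, and almost all these restrictions have integer fluxes. So we may assume that $n=m$ and $L=\{0\}$. Let $F\in\FZ(\R^m)$ equal $\omega$ outside $B_1$.

Let $F_h:=\mathcal Rc$ be given by Proposition \ref{grid} with $\mathfrak h\equiv h$. It has finitely many integer charges, whose sum is $1$. Outside $B_2$ it equals $Wc$, and there $|F_h-\omega|\leq Ch|x|^{-m}$. Since $|\omega|^{p-1}|x|^{-m}$ is integrable at infinity,
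\begin{equation}\label{l1conv}
\int_{\R^m}\big||F_h|^p-|F|^p\big|\to0\qquad\text{as }h\to0 .
\end{equation}

Call a closed ball $B$ of radius $r\geq0$ \emph{good} if $\int_B|F_h|^p\geq\theta_0r^s$. The charges themselves form a family of disjoint good balls of radius zero. At any stage, choose a ball of the family with nonzero total charge, and enlarge it concentrically until it touches another one. By H\"older's inequality, $F_h$ has on each of the spheres crossed at least the energy of a unit monopole placed at the center. So the ball remains good.

We then replace two intersecting balls by a ball containing both, with radius at most the sum of their radii, and repeat until the family is disjoint again. The new balls are good, because $r\mapsto r^s$ is subadditive. After finitely many stages a single ball is left. We enlarge it to a good ball $B\supset B_1$, of radius $r$. As $|\omega|$ is radially decreasing,
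$$\int_B|F_h|^p\geq\theta_0r^s\geq\int_B|\omega|^p .$$
Since $F=\omega$ outside $B_1$, \eqref{l1conv} gives $\int_{B_1}|F|^p\geq\int_{B_1}|\omega|^p$.
\end{proof}

\begin{thebibliography}{NVV}
\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem[BCL]{BCL} H. Brezis, J.-M. Coron, E. H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.
\bibitem[BN]{BN} H. Brezis, L. Nirenberg, \emph{Degree theory and BMO, I}, Selecta Math. 1 (1995), 197--263.
\bibitem[CS]{CS} L. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.
\bibitem[Ca]{Ca} R. Caniato, \emph{The strong $L^p$-closure of vector fields with finitely many integer singularities on $B^3$}, arXiv:2009.01050.
\bibitem[CN]{CN} J. Cheeger, A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013), 965--990.
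\bibitem[Fe]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem[FF]{FF} H. Federer, W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.
\bibitem[Ham]{Ham} C. Hamburger, \emph{Regularity of differential forms minimizing degenerate elliptic functionals}, J. Reine Angew. Math. 431 (1992), 7--64.
\bibitem[HKL]{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.
\bibitem[HL1]{HL1} R. Hardt, F.-H. Lin, \emph{The singular set of an energy minimizing map from $B^4$ to $S^2$}, Manuscripta Math. 69 (1990), 275--289.
\bibitem[HL2]{HL2} R. Hardt, F.-H. Lin, \emph{Singularities for $p$-energy minimizing unit vectorfields on planar domains}, Calc. Var. 3 (1995), 311--341.
\bibitem[IL]{IL} T. Iwaniec, A. Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. 125 (1993), 25--79.
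\bibitem[J]{J} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg-Landau functionals}, SIAM J. Math. Anal. 30 (1999), 721--746.
\bibitem[KR]{KR} T. Kessel, T. Rivi\`ere, \emph{Singular bundles with bounded $L^2$-curvatures}, Boll. Unione Mat. Ital. (9) 1 (2008), 881--901.
\bibitem[Lin]{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.
\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem[Mi]{Mi} M. Mi\'skiewicz, \emph{On H\"older regularity of the singular set of energy minimizing harmonic maps into closed manifolds}, arXiv:1806.08607.
\bibitem[NVV]{NVV} A. Naber, D. Valtorta, G. Veronelli, \emph{Quantitative regularity for $p$-harmonic maps}, Comm. Anal. Geom. 27 (2019), 111--159.
\bibitem[P1]{P1} M. Petrache, \emph{Interior partial regularity for minimal $L^p$-vector fields with integer fluxes}, arXiv:1204.0209.
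\bibitem[P2]{P2} M. Petrache, \emph{Notes on a slice distance for singular $L^p$-bundles}, arXiv:1204.0175.
\bibitem[PR1]{PR1} M. Petrache, T. Rivi\`ere, \emph{Weak closure of singular abelian $L^p$-bundles in $3$ dimensions}, arXiv:1007.0668.
\bibitem[PR2]{PR2} M. Petrache, T. Rivi\`ere, \emph{The resolution of the Yang-Mills Plateau problem in super-critical dimensions}, arXiv:1306.2010.
\bibitem[Sa]{Sa} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998), 379--403.
\bibitem[SU]{SU} R. Schoen, K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982), 307--335.
\bibitem[Si1]{Si1} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.
\bibitem[Si2]{Si2} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.
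\bibitem[Si3]{Si3} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. 5 (1997), 391--407.
\bibitem[Ste]{Stein} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem[St]{St} D. Stern, \emph{$p$-harmonic maps to $S^1$ and stationary varifolds of codimension $2$}, arXiv:1802.03053.
\bibitem[U]{U} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977), 219--240.
\bibitem[W]{W} H. Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.
\end{thebibliography}
\end{document}
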